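\documentclass[runningheads]{llncs}
\usepackage{amsmath,amssymb}

\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\ns}{|\!|\!|\sigma|\!|\!|}

\begin{document}
\title{Asymptotically Free Group Field Theory from Gibbs Ensembles of Tetrahedra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Generalized Gibbs states of quantum tetrahedra have been related to group field theories by a formal coherent state expansion, whose remainder was left uncontrolled. We turn this relation into a limit theorem for tetrahedra with $SU(2)$ data, exact closure and quartic melonic gluing. The state is the maximum entropy state of four fixed observables, with no cutoff on spins or on particle number. At small renormalized coupling, we construct a trajectory of its four temperatures along which all reduced density matrices converge to the correlation functions of a non-Gaussian group field theory measure. The result holds for kinetic terms of every order $p\geq3$. It includes the endpoint $p=3$, where the theory is just renormalizable and asymptotically free.
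\end{abstract}

\section{Quanta of Space and Their Field Theories}

Several approaches to quantum gravity build space out of quantum tetrahedra, and expect the continuum to arise from their collective behaviour. This behaviour has two descriptions. One is the quantum statistical mechanics of tetrahedra on a Fock space, with equilibrium defined by the maximum entropy principle \cite{Jaynes}. The other is group field theory, a functional integral whose Feynman diagrams are labelled 2-complexes.

Following a proposal of Oriti \cite{Oriti}, Chirco and Kotecha \cite{CK} connected the two by evaluating a Gibbs trace in field coherent states (see also \cite{CKO}). They obtained a splitting $Z=Z_0+Z_{\mathcal O(\hbar)}$, where $Z_0$ is a formal group field integral and the second term collects operator ordering corrections. That term is not estimated, and the ultraviolet divergences of $Z_0$ are not treated.

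For ordinary Bose gases the passage from Gibbs states to fields is rigorous, by work of Lewin, Nam and Rougerie \cite{LNR15,LNR21} and of Fr\"ohlich, Knowles, Schlein and Sohinger \cite{FKSS17,FKSS22}. It now reaches the $\Phi^4_3$ and $P(\Phi)_2$ measures \cite{NZZ,NYZ,Liang}. These limits are super-renormalizable and have a Hilbert--Schmidt covariance. They need no renormalization of the field strength or of the leading coupling. On the side of tensorial field theories, the constructions in \cite{Lahoche,RVT4,CF} are also super-renormalizable, and they start from a classical action. Just renormalizable quartic models are known to be perturbatively asymptotically free \cite{Riv}, and a constructive programme for them is set out in \cite{RVT5}.

Here we derive a renormalized non-Abelian group field theory from the quantum Gibbs state, throughout its renormalizable range. To our knowledge this is the first rigorous derivation of a renormalized group field theory, and the first of any just renormalizable field theory, from many-body Gibbs states.

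Four known ideas enter the proof. Melonic quartic Hamiltonians are Casimir operators, as in tensor quantum mechanics \cite{KMPT}. Quartic interactions can be traded for intermediate fields \cite{FKSS22,Lahoche,RVT4}. The melonic self-energy obeys a closed equation \cite{LOR}, which is analogous to the counterterm problem of \cite{FKSS17,LNR21}. Large fields can be controlled by a cutoff adapted to their size, following Nelson \cite{Nelson}.

\section{Gibbs States for Area and Gluing}\label{sec:model}

We label the irreducible representations of $SU(2)$ by their dimension $d=2j+1$, which also measures the area of a face. The Hilbert space of one closed tetrahedron splits into blocks,
\begin{equation}
\mcH=L^2(SU(2)^4/SU(2))=\bigoplus_{\bd}\mathbb C^{d_1}\otimes\dots\otimes\mathbb C^{d_4}\otimes\mathrm{Inv}(\bd).
\end{equation}
Write $|\bd|=\max_I d_I$, $\iota(\bd)=\dim\mathrm{Inv}(\bd)$, and $D(\bd)=d_1d_2d_3d_4\,\iota(\bd)$ for the dimension of a block. Since $\iota\le\min_I d_I$,
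\begin{equation}\label{count}
\sum_{|\bd|<2q}D\lesssim q^9,\qquad \sum_{|\bd|<2q,\ d_1=d}D\lesssim d^2q^6 .
\end{equation}
The Clebsch--Gordan rule also gives
\begin{equation}\label{box}
\iota(\bd)=d_1\quad\text{if } d_1\le q,\quad d_2,d_3,d_4\in(2q,3q],\quad \textstyle\sum_I d_I\text{ is even},
\end{equation}
because every component of $d_1\otimes d_2$ then occurs in $d_3\otimes d_4$.

Many tetrahedra live on the bosonic Fock space over $\mcH$, with ladder operators $\hat\varphi,\hat\varphi^*$ and second quantization $\dG$. Let $e^{I,d}_{aa'}$ be the matrix units of the $I$-th factor on the blocks with $d_I=d$, extended by zero. Set $\hat E^{I,d}_{aa'}=\dG(e^{I,d}_{aa'})$ and $\hat N_{I,d}=\sum_a\hat E^{I,d}_{aa}$. Our observables are
\begin{equation}
\hat A_m=\sum_{I,d}d^m\hat N_{I,d},\qquad
\hat V=\sum_{I,d}\frac1d\sum_{a,a'}:\!\hat E^{I,d}_{aa'}\hat E^{I,d}_{a'a}\!:\;.
\end{equation}
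The $\hat A_m$ are moments of the face areas. In particular $\hat A_0$ is four times the particle number $\hat N$, and $\hat A_2-\hat A_0$ is the second quantized Laplacian. Dropping the normal ordering in $\hat V$ adds $\hat A_0$.

By Schur orthogonality, the coherent state symbol of $\hat V$ is
\begin{equation}
V[\psi]=\sum_I\int_{SU(2)}|\langle\psi,L_I(u)\psi\rangle|^2\,\rd u ,
\end{equation}
where $L_I$ is left translation of the $I$-th argument. This is the quartic melonic vertex. It glues four tetrahedra into two pairs along three faces each, and joins the pairs along the remaining faces.

Fix $p\ge3$. Maximizing entropy at given averages of $\hat A_0,\hat A_2,\hat A_p,\hat V$ yields
\begin{equation}\label{gibbs}
\hat\rho_\beta=Z_\beta^{-1}e^{-\hat C_\beta},\qquad
\hat C_\beta=\beta_0\hat A_0+\beta_2\hat A_2+\beta_p\hat A_p+\beta_V\hat V .
\end{equation}
We let $\beta$ depend on a parameter $\eps\to0$, which sets the commutator of the rescaled field $\sqrt\eps\,\hat\varphi$. The rescaled reduced density matrices on $\mcH^{\otimes n}$ are
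\[
\langle \otimes_i v_i,\gamma^{(n)}_\eps\otimes_i v_i'\rangle
=\eps^n\Tr\big[\hat\rho_{\beta(\eps)}\,\hat\varphi^*(v'_1)\cdots\hat\varphi^*(v'_n)\hat\varphi(v_n)\cdots\hat\varphi(v_1)\big].
\]

With propagator $|\bd|^{-p}$, spins of size $q$ contribute $q^{6-2p}$ to the one-loop melonic vertex correction, by \eqref{count} and \eqref{box}. The theory is therefore just renormalizable at $p=3$ (compare \cite{COR}). For a coupling $g\in(0,1]$ we put
\[
\ell(x)=1+g\log\max(x,1)\quad\text{if }p=3,\qquad \ell(x)=1\quad\text{if }p>3 .
\]
Constants $c,C$, and those implicit in $\lesssim$, $\asymp$ and $O(\cdot)$, may depend on $p$ and on fixed exponents. They do not depend on $g$ or $\eps$.

\begin{theorem}\label{main}
Let $p\ge3$ and let $g>0$ be sufficiently small. For small $\eps$ there are temperatures $\beta(\eps)$ with
\[
\beta_V=\lambda\eps^2/2,\qquad \beta_p=\lambda\eps/g,\qquad \lambda=\lambda(\eps)\asymp g\,\ell(1/\eps),
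\]
and there is a probability measure $\mu$ on distributions on $SU(2)^4/SU(2)$, such that the following hold as $\eps\to0$.
\begin{enumerate}
\item[(a)] For every $n$, $\gamma^{(n)}_\eps\to\int|\psi^{\otimes n}\rangle\langle\psi^{\otimes n}|\,\rd\mu(\psi)$ in the Schatten $3$-norm.
\item[(b)] The measure $\mu$ is the weak limit of the regularized group field measures
\[
\rd\mu_\eps\propto e^{-C_\eps[\psi]-\langle\psi,M_\eps\psi\rangle}\,\mathcal D\psi
\]
defined in Section~\ref{sec:exact}. Here $C_\eps[\psi]$ is the expectation of $\hat C_{\beta(\eps)}$ in the coherent state $\psi/\sqrt\eps$, and $M_\eps$ is an ultraviolet regulator that tends to zero on every block.
\item[(c)] The measure $\mu$ is not Gaussian. On the block $\bd$, its covariance is bounded above and below by constant multiples of $|\bd|^{-p}\ell(|\bd|)^{-1}$.
\end{enumerate}
\end{theorem}

If the field is normalized so that the term of order $p$ has unit coefficient, the bare quartic coupling is $2\beta_V/\beta_p^2=g^2/\lambda$. At $p=3$ this gives
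\begin{equation}
\frac{2\beta_V}{\beta_p^2}\asymp\frac{g}{1+g\log(1/\eps)}\longrightarrow0 ,
\end{equation}
while the limit remains interacting. This is asymptotic freedom. Part (c) and \eqref{box} also show that the covariance is not Hilbert--Schmidt for $3\le p\le9/2$.

\section{Statistically Glued Tetrahedra}

We first choose the temperatures. We then rewrite the quantum state exactly as an integral over random matrices, bound this integral uniformly, and pass to the limit.

Throughout, $g$ and $\eps$ are small, and $\sum_q$ runs over $q=1,2,4,\dots$. For $x,y,m\ge1$ we use $\ell(xy)\le\ell(x)\ell(y)$, $\ell(x^m)\le m\ell(x)$ and $\ell(x)\le1+\log x$.

\subsection{Running temperatures}

Given a dressed face energy $f$, define the following scalars on each block, and the tadpole $t_d$:
\begin{equation}
h=\sum_I f(d_I),\qquad b=\frac{\eps}{e^{\eps h}-1},\qquad t_d=\frac1{d^2}\sum_{\bd:\,d_1=d}D\,b .
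\end{equation}
With $\nu=\eps\sum_{n\ge1}\delta_{n\eps}$ we have $b=\int e^{-\alpha h}\rd\nu(\alpha)$ and $b(b+\eps)=\int\alpha e^{-\alpha h}\rd\nu(\alpha)$. Note that $\nu((0,x])\le x$.

\begin{lemma}\label{lem:run}
There are a function $f=f_\eps\ge d^p/2$ and numbers $\lambda,s_0,s_2$ such that
\begin{equation}\label{hartree}
f(d)-\lambda t_d=\lambda\big(d^p/g+s_2(d^2-1)-s_0\big)\qquad(d\in\mathbb N).
\end{equation}
They satisfy $f(d)\asymp d^p\ell(d)$ for $d\le1/\eps$, $\lambda\asymp g\ell(1/\eps)$, and
\begin{equation}\label{rencond}
\frac1\lambda+\sum_{\bd:\,d_1=1}D\,b(b+\eps)\le\frac1g .
\end{equation}
As $\eps\to0$, the numbers $1/\lambda$ and $f_\eps(d)$, $d\in\mathbb N$, converge.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the set of $f\in C^1[1,\infty)$ with locally Lipschitz derivative and
\[
f\ge d^p/2,\qquad f(1)\le2,\qquad |df'-pf|\le f/4,\qquad d^2|f''|\le p^2f\ \text{ a.e.}
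\]
This set is nonempty, convex and compact in $C^1_{\rm loc}$. Its elements obey
\begin{equation}\label{growth}
(d'/d)^{11/4}\le f(d')/f(d)\le(d'/d)^{p+1/4}\qquad(d'\ge d).
\end{equation}

\emph{Step 1: kernel bounds.} Fix $f\in\mathcal C$. Define $k=k(\alpha)$ by $f(k)=1/\alpha$, with $k=1$ if $\alpha\ge1/f(1)$. Let $\chi_d=\sin d\theta/\sin\theta$ be the characters, so that Haar measure is $\frac2\pi\sin^2\theta\,\rd\theta$ on $[0,\pi]$. Put
\[
K=\sum_{d\ge1}\eta(d)\chi_d,\qquad \eta(d)=d\,e^{-\alpha f(d)},\qquad \omega=2-\chi_2\asymp\theta^2 .
\]
The fusion rule gives $\omega K=-\sum_d\Delta^2\eta(d)\chi_d$, where $\Delta^2$ is the central second difference and $\eta(0)=0$.

We have $|\eta''|\lesssim d^{-1}\min(\alpha f,1)e^{-\alpha f/2}$. By \eqref{growth}, $\alpha f(d)\le d/k$ for $d<k$, and $\alpha f(d)\ge\max(\alpha/2,d/k-1)$ for all $d$. Hence
\[
|\Delta^2\eta(d)|\lesssim k^{-1}e^{-c\alpha-cd/k}.
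\]
For $d=1$ this follows directly from $|\Delta^2\eta(1)|\lesssim\alpha e^{-\alpha/2}$. Since $|\chi_d|\le\min(d,1/\sin\theta)$, we obtain
\begin{equation}\label{K}
|K|\lesssim k^3,\quad |\omega K|\lesssim\min(k,1/\sin\theta),\quad \|K\|_2\lesssim k^{3/2},\quad \|\omega K\|_2\lesssim k^{-1/2}.
\end{equation}
Here and below, bounds by powers of $k$ carry a factor $e^{-c\alpha}$ that we do not display.

For real $d\ge1$ define $\zeta$ by
\[
\frac{\sin d\theta}{d}=\sin\theta\Big(1-\frac{d^2-1}{6}\,\omega\Big)+\zeta(d,\theta).
\]
Taylor's formula for $\sin y/y$ gives $|\partial_d^i\zeta|\lesssim d^{4-i}\theta^5$ for $i\le2$. For integer $d$ we also have $|\zeta|\lesssim d^4\omega^2\sin\theta$, since $|\sin d\theta|\le d\sin\theta$. Set
\[
S=\int K^3\rd u,\qquad S_2=\frac16\int\omega K^3\rd u,\qquad S_4(d)=\frac2\pi\int_0^\pi\zeta K^3\sin\theta\,\rd\theta .
\]
Because $\iota(\bd)=\int\prod_I\chi_{d_I}\rd u$, we have $S\ge0$ and
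\begin{equation}\label{tad}
t_d=\int e^{-\alpha f(d)}\big[S-(d^2-1)S_2+S_4(d)\big]\rd\nu .
\end{equation}
From \eqref{K},
\begin{equation}\label{S}
S\lesssim k^6,\qquad |S_2|\lesssim k^4,\qquad |\partial_d^iS_4|\lesssim d^{4-i}k^2 .
\end{equation}
For the last bound, the range $\theta<\pi/2$ contributes $\int\theta^6\min(k^9,\theta^{-9})\rd\theta\lesssim k^2$, and the range $\theta>\pi/2$ contributes $O(k)$.

For $q\ge2$, the set where $k\in[q,2q)$ has $\nu$-measure at most $1/f(q)$, and $\alpha\asymp1/f(q)$ on it. For $q=1$ we use the factor $e^{-c\alpha}$. Thus, if $w$ is a minimum of two powers,
\begin{equation}\label{dyadic}
\int e^{-c\alpha}k^m w(\alpha x)\,\rd\nu\lesssim\sum_q\frac{q^m}{f(q)}\,w\Big(\frac{x}{f(q)}\Big).
\end{equation}
Take $x\asymp f(d)$ and $w(y)=\min(y^a,y^{-a'})$ with $a,a'\ge0$. By \eqref{growth} and $f(q)\ge q^3/2$, this sum is
\begin{equation}\label{dyadic2}
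\lesssim d^{m-3}\qquad\text{if }-11a'/4<m-3<11a/4 .
\end{equation}

\emph{Step 2: existence.} Define
\begin{align*}
\Psi(x)&=x-g\int(e^{-\alpha x}-1+\alpha x)S\,\rd\nu,\\
\Phi(x)&=\Psi(x)-x\Psi'(x)=g\int\big(1-(1+\alpha x)e^{-\alpha x}\big)S\,\rd\nu,\\
B(d,x)&=(d^2-1)\int(1-e^{-\alpha x})S_2\,\rd\nu+\int e^{-\alpha x}S_4(d)\,\rd\nu .
\end{align*}
We will solve
\begin{equation}\label{closed}
\Psi(f(d))=P(d),\qquad P(d):=d^p+gB(d,f(d)).
\end{equation}
Apply \eqref{dyadic2} with $(m,a,a')=(4,1,0)$ and $(2,0,1)$. This gives
\begin{equation}\label{B}
|d^ix^j\partial_d^i\partial_x^jB|\lesssim d^3\qquad(i+j\le2,\ x\asymp f(d)).
\end{equation}
So the $i$-th derivative of $P-d^p$ is $O(gd^{3-i})$ for $i\le2$. Next, \eqref{dyadic} with $w=\min(1,y^2)$ and \eqref{growth} give, at $x=f(d)$,
\begin{equation}\label{Phi}
\Phi+x\Phi'\lesssim\frac g{f(d)}\Big[\sum_{q\le d}q^6\Big(\frac dq\Big)^{p+\frac14}+\sum_{q>d}q^6\Big(\frac dq\Big)^{\frac{33}4}\Big]\lesssim\frac{g\,d^{p+3}}{f(d)} .
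\end{equation}
Both $\Phi$ and $\Phi'$ are nonnegative. Likewise $0\le f(1)-\Psi(f(1))\lesssim g$. Now define
\[
\mathcal Tf=Pz,\qquad z(d)=\frac{f(1)}{\Psi(f(1))}+\int_1^d\frac{f'(y)\,\Phi(f(y))}{P(y)^2}\,\rd y .
\]
By \eqref{Phi},
\begin{equation}\label{z}
1\le z(1)\le1+Cg,\qquad 0\le z'\lesssim gd^{2-p},\qquad |z''|\lesssim gd^{1-p}.
\end{equation}
Hence $F=\mathcal Tf$ satisfies $F\ge(1-Cg)d^p$, $F(1)\le1+Cg$, $dF'/F=p+O(g)$ and $d^2F''/F=p(p-1)+O(g)$. So $\mathcal T$ maps $\mathcal C$ into itself.

At fixed $\eps>0$ all sums converge exponentially, uniformly on $\mathcal C$, so $\mathcal T$ is continuous. The Schauder--Tychonoff theorem gives a fixed point $f=Pz$. At this point
\[
(1/z)'=-f'\Phi(f)/f^2=\big(\Psi(f)/f\big)',
\]
and $1/z=\Psi(f)/f$ at $d=1$. Thus $\Psi(f)=f/z=P$, which is \eqref{closed}.

\emph{Step 3: the bare parameters.} Define
\[
\frac1\lambda=\frac1g-\int\alpha S\,\rd\nu,\qquad s_0=\int S\,\rd\nu,\qquad s_2=\int S_2\,\rd\nu .
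\]
Then $g/\lambda=\lim_{x\to\infty}\Psi(x)/x$, so $\lambda=gz(\infty)$. For $p>3$, \eqref{z} gives $z\asymp1$, and the stated sizes of $f$ and $\lambda$ follow.

Let $p=3$. Then \eqref{z} gives $z\lesssim\ell$. Suppose $x=f(d)\le1/\eps$. The interval $[1/x,2/x]$ has $\nu$-measure at least $1/(2x)$. On it $S\gtrsim d^6$, by \eqref{box} if $d\ge6$ and by the trivial representation otherwise. So $\Phi(x)\gtrsim gd^6/x$ and $z'\gtrsim g/d$. This applies to all $d\le\eps^{-1/4}$. As $z$ increases, we get $z\asymp\ell$ on $[1,1/\eps]$.

Since $\nu$ is supported in $[\eps,\infty)$, we also have $\Phi\le gs_0\lesssim g/\eps$. Hence $z'\lesssim g\eps^{-1}d^{-3}$, and $z(\infty)\le z(1/\eps)+Cg$. This proves $\lambda\asymp g\ell(1/\eps)$.

For all $p$ we have $\Psi(x)/g=x/\lambda+\int(1-e^{-\alpha x})S\,\rd\nu$. Inserting this and \eqref{tad} into \eqref{closed} gives \eqref{hartree}. The sum in \eqref{rencond} equals $\int\alpha e^{-\alpha f(1)}S\,\rd\nu$, which proves that inequality.

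\emph{Step 4: convergence.} Let $f$ be a limit point of $f_\eps$ in $\mathcal C$. Then $f\asymp d^p\ell(d)$ everywhere. At fixed $d$, the range $k\ge q_0$ contributes $O(1/q_0)$ to \eqref{closed}, uniformly in $\eps$, by \eqref{dyadic}. What remains are convergent Riemann sums. So $f$ solves \eqref{closed} with $\nu$ replaced by Lebesgue measure, for which \eqref{dyadic} and \eqref{B} still hold.

Let $f_1,f_2$ be two limit points, and let $\delta$ denote the difference of the corresponding quantities. The number
\[
M=\sup_{d\in\mathbb N}\frac{|\delta f(d)|}{d^{p+1/2}\ell(d)}
\]
is finite. Since $f_1\asymp f_2$, Parseval's identity gives $\|\delta K\|_2\lesssim Mk^2$. By \eqref{K}, $\|\omega^iK^2\|_2\lesssim k^{9/2-2i}$ for $i=0,1,2$. For integer $d$, Cauchy--Schwarz then yields
\[
|\delta S|\lesssim Mk^{13/2},\qquad |\delta S_2|\lesssim Mk^{9/2},\qquad |\delta S_4|\lesssim Md^4k^{5/2}.
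\]
At $x=f_2(d)$, \eqref{dyadic2} gives $|\delta B|\lesssim Md^{7/2}$. Using \eqref{dyadic} with $w=\min(y,y^2)$,
\[
|\delta\Psi|\lesssim gM\Big[x\sum_{q\le d}\frac{q^{1/2}}{\ell(q)^2}+\sum_{q>d}q^{7/2}\Big(\frac dq\Big)^{11/2}\Big]\lesssim gMd^{p+1/2}.
\]

The function $\Psi_1$ is concave, and $\Psi_1'(f_1)=P_1'/f_1'\asymp1/\ell$. With \eqref{B}, this gives $\partial_x(\Psi_1-gB_1)\gtrsim1/\ell(d)$ for $x$ between $f_1(d)$ and $f_2(d)$. Subtracting the two equations \eqref{closed} now yields $M\le CgM$, so $M=0$.

Therefore $f_\eps$ converges on $\mathbb N$. For $p=3$, $1/\lambda\to0$. For $p>3$, $\int\alpha S\,\rd\nu$ converges, because its tails are bounded by those of $\sum_qq^{6-2p}$. \qed
\end{proof}

We choose
\begin{equation}\label{betas}
\beta_V=\frac{\lambda\eps^2}2,\quad \beta_p=\frac{\lambda\eps}g,\quad \beta_2=\lambda\eps s_2,\quad \beta_0=\lambda\eps\Big(\frac\eps2-s_0-s_2\Big).
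\end{equation}
By \eqref{hartree}, completing the square gives
\begin{equation}\label{square}
\hat C_\beta=\eps\,\dG(h)+\hat W-2\lambda\sum_dd^2t_d^2,\qquad \hat W=\sum_{I,d}\hat W_{I,d},
\end{equation}
where
\[
\hat W_{I,d}=\frac\lambda{2d}\sum_{a,a'}\big(\eps\hat E^{I,d}_{aa'}-d\,t_d\delta_{aa'}\big)^*\big(\eps\hat E^{I,d}_{aa'}-d\,t_d\delta_{aa'}\big)\ge0 .
\]
These operators commute with one another and with $\dG(h)$. They preserve the finite-dimensional subspaces in which every block has a fixed occupation number. So \eqref{gibbs} is a well-defined density operator, proportional to $e^{-\eps\dG(h)}e^{-\hat W}$.

\subsection{Exact intermediate fields}\label{sec:exact}

Let $W[\psi]$ be obtained from $\hat W$ by replacing $\eps\hat E^{I,d}_{aa'}$ with $\langle\psi,e^{I,d}_{aa'}\psi\rangle$. We define $\mu_\eps$ as the normalized product of $e^{-W[\psi]}$ and the complex Gaussian measure on $\mcH$ with trace class covariance $b$. By \eqref{hartree}, its action is the one in Theorem~\ref{main}(b), up to a constant, with
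\[
M_\eps=(e^{\eps h}-1)/\eps-h-2\lambda\eps .
\]
We treat $\hat\rho_\beta$ and $\mu_\eps$ together, as the quantum and the classical case.

Put $\Lambda=\eps^{-1/2}$. For now we keep only the terms $d\le\Lambda$ of the interaction, and mark the resulting quantities with a prime. The other terms are restored in Section~\ref{sec:limit}.

For $d\le\Lambda$, let $\sigma_{I,d}$ be independent Hermitian $d\times d$ matrices with density proportional to $\exp(-\frac d{2\lambda}\Tr\sigma_{I,d}^2)$. Denote their expectation by $\Ex_{\rm b}$, and set $\sigma_{I,d}=0$ for $d>\Lambda$. Let $\Sigma$ act on the block $\bd$ as $\sum_I\sigma_{I,d_I}$, each term on its own factor. In the classical case, Gaussian integration gives
\[
e^{-W'[\psi]}=\Ex_{\rm b}\,e^{i\langle\psi,\Sigma\psi\rangle-i\Tr b\Sigma}.
\]

The quantum generators do not commute, but the correction is explicit. For Hermitian $X$ with eigenvalues $x_a$ let
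\[
j(X)=\prod_{a<a'}\frac{\sin((x_a-x_{a'})/2)}{(x_a-x_{a'})/2},\qquad \mathcal J=\prod_{I,\,d\le\Lambda}j(\eps\sigma_{I,d}).
\]
The next identity is a form of the known relation between Gaussians on a Lie algebra and heat kernels on the group.

\begin{lemma}\label{lem:exact}
We have $e^{-\hat W'}=\Ex_{\rm b}\big[\mathcal J\,e^{i\eps\dG(\Sigma)-i\Tr b\Sigma}\big]/\Ex_{\rm b}\mathcal J$.
\end{lemma}

\begin{proof}
Since $\Tr b\Sigma=\sum_{I,d}d\,t_d\Tr\sigma_{I,d}$, both sides factorize over $(I,d)$. Fix one pair. The $\hat E_{aa'}$ generate a representation of $U(d)$. Consider an irreducible component with highest weight $w$ and character $\chi_w$, and put $\varrho_a=(d+1)/2-a$.

The Gaussian average is invariant under conjugation, so it acts on this component as a scalar, equal to its normalized trace. Kirillov's formula \cite{Kirillov} states that
\[
j(X)\frac{\chi_w(e^{iX})}{\chi_w(1)}=\int_{U(d)}e^{i\Tr(XU\,\mathrm{diag}(w+\varrho)\,U^*)}\,\rd U .
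\]
The numerator is therefore $\exp\big(-\frac\lambda{2d}\sum_a(\eps w_a+\eps\varrho_a-d\,t_d)^2\big)$. The denominator is $\exp(-\frac\lambda{2d}\eps^2|\varrho|^2)$. On this component $\sum\hat E_{aa'}\hat E_{a'a}=|w+\varrho|^2-|\varrho|^2$ and $\hat N_{I,d}=\sum_aw_a$. So the quotient is $e^{-\hat W_{I,d}}$. \qed
\end{proof}

At fixed $\sigma$ the remaining trace, or field integral, is Gaussian, and $\Sigma$ commutes with $h$. On each block introduce the measure
\[
\rd\mathfrak m=e^{-\alpha h}\rd\nu\ \ \text{(quantum)},\qquad \rd\mathfrak m=e^{-\alpha/b}\rd\alpha\ \ \text{(classical)}
\]
on $(0,\infty)$, and put $\kappa_n=\int\alpha^{n-1}\rd\mathfrak m$. In both cases $\kappa_1=b$ and $\kappa_2\ge b^2$.

An eigenvalue $x$ of $\Sigma$ contributes $e^{-ibx}(1-e^{-\eps h})/(1-e^{-\eps(h-ix)})$ to the normalized quantum trace. It contributes $e^{-ibx}/(1-ibx)$ to the classical integral. In both cases this factor is $e^{-\kappa_2x^2/2+r(x)}$ and the propagator is $G(x)$, where
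\[
r(x)=\int\Big(e^{i\alpha x}-1-i\alpha x+\frac{\alpha^2x^2}2\Big)\frac{\rd\mathfrak m}\alpha,\qquad G(x)=\int e^{i\alpha x}\rd\mathfrak m .
\]
For every real $x$,
\begin{equation}\label{r}
|G|\le b,\qquad |r|\le\frac{\kappa_3|x|^3}6,\qquad 0\le\operatorname{Re}r\le\min\Big(\frac{\kappa_2x^2}2,\frac{\kappa_4x^4}{24}\Big).
\end{equation}
We have $\kappa_n\lesssim h^{-n}e^{-\eps h/4}$ in both cases. Lemma~\ref{lem:run} for $|\bd|\le1/\eps$, and the exponential factor for larger $|\bd|$, give
\begin{equation}\label{kappa}
\kappa_n\lesssim\big(|\bd|^p\ell(|\bd|)\big)^{-n}\qquad(n\le4).
\end{equation}

Let $\Tr_\bd$ be the trace over one block. For $L\ge0$ define
\[
Q_L(\sigma)=\sum_{I,d}\frac d\lambda\Tr\sigma_{I,d}^2+\sum_{|\bd|>L}\kappa_2\Tr_\bd\Sigma^2,\qquad R(\sigma)=\sum_\bd\Tr_\bd r(\Sigma).
\]
Let $\Pb_L$ be the Gaussian measure with density $e^{-Q_L/2}/\mathcal Z_L$. Write $\Ex_L$ for its expectation, and $\Ex=\Ex_0$. Lemma~\ref{lem:exact} and Wick's theorem give the exact formula
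\begin{equation}\label{gamma}
\gamma_\eps'^{(n)}=n!\,P_{\rm sym}\frac{\Ex\big[\mathcal Je^{R}\,G(\Sigma)^{\otimes n}\big]}{\Ex\big[\mathcal Je^R\big]} ,
\end{equation}
where $P_{\rm sym}$ projects on symmetric tensors. The trace and the expectation may be exchanged because $\hat N^ne^{-\eps\dG(h)}$ is trace class. The moments of $\mu'_\eps$ are given by the same formula with $\mathcal J=1$. All effects of operator ordering are thus contained in $\mathcal J$ and in the choice of $\mathfrak m$.

\subsection{Gluing fluctuations}

At $p=3$ the bare term of $Q_L$ vanishes as $\eps\to0$. The other term involves only the sum over the four faces, in which cancellations could occur. The next lemma controls them. We measure fields by
\[
\ns=\sup_{I,d}\frac{\|\sigma_{I,d}\|}{\sqrt{g\ell(d)}},
\]
so that $\|\Sigma\|\le4\sqrt{g\ell(|\bd|)}\,\ns$ on the block $\bd$.

\begin{lemma}\label{lem:gauss}
For all $L,y\ge0$,
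\begin{gather}
Q_L(\sigma)\gtrsim\sum_{I,d}\frac{d\,\Tr\sigma_{I,d}^2}{g\,\ell(\max(d,L))},\qquad Q_0(\sigma)\lesssim\sum_{I,d}\frac{d\,\Tr\sigma_{I,d}^2}{g\,\ell(d)},\label{Q}\\
\Pb_L(\ns\ge y)\lesssim e^{-cy^2/\ell(L)}.\label{tail}
\end{gather}
\end{lemma}

\begin{proof}
For the upper bound, use $\Tr_\bd\Sigma^2\le4\sum_I(D/d_I)\Tr\sigma_{I,d_I}^2$. By \eqref{count} and \eqref{kappa},
\[
\frac1{d^2}\sum_{\bd:\,d_I=d}D\kappa_2\lesssim\sum_{q>d/2}\frac{q^{6-2p}}{\ell(q)^2}\lesssim\frac1{g\ell(d)} .
\]
Also $\lambda\gtrsim g\ell(d)$ for $d\le\Lambda$. This proves the second bound in \eqref{Q}.

For $p>3$ the lower bound follows from $\lambda\lesssim g$. Let $p=3$. Write $\sigma_{I,d}=\sigma^\circ_{I,d}+\tau_{I,d}\mathbf 1$ with $\sigma^\circ_{I,d}$ traceless, and put $T(\bd)=\sum_I\tau_{I,d_I}$. Then
\[
\Tr_\bd\Sigma^2=D\Big(\sum_I\frac{\Tr(\sigma^\circ_{I,d_I})^2}{d_I}+T(\bd)^2\Big).
\]
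By symmetry it suffices to consider $I=1$, and we drop this index.

Fix $d$ and a dyadic $q$ with $\max(3d,L)\le q\le\eps^{-1/4}$. There are $q^3/2$ triples $(d_2,d_3,d_4)$ satisfying \eqref{box} with $d_1=d$. The same triples satisfy it with $d_1=3d$. On all these blocks $D\gtrsim d^2q^3$ and $\eps h\lesssim1$, so $\kappa_2\ge b^2\gtrsim q^{-6}\ell(q)^{-2}$. Different $q$ give disjoint sets of triples. Moreover,
\begin{equation}\label{bubble}
\frac1\lambda+\sum_{\max(3d,L)\le q\le\eps^{-1/4}}\frac1{\ell(q)^2}\gtrsim\frac1{g\,\ell(\max(d,L))} .
\end{equation}
Indeed, comparison with an integral bounds the sum below by a constant times
\[
\frac1{g\,\ell(2\max(3d,L))}-\frac1{g\,\ell(\eps^{-1/4})},
\]
and $1/\lambda$ is at least a constant times the subtracted term. This proves the lower bound for the traceless parts.

For the scalar parts, put
\[
w_d=\frac{d^2}{g\,\ell(\max(d,L))},\qquad U_d=\frac{d^2\tau_d^2}\lambda+\sum_{|\bd|>L,\ d_1=d}D\kappa_2T^2 .
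\]
Then $\sum_dU_d\le Q_L$. Changing $d_1$ from $3d$ to $d$ changes $T$ by $\tau_d-\tau_{3d}$. So the triples above, with \eqref{bubble}, give
\[
w_d(\tau_d-\tau_{3d})^2\lesssim U_d+U_{3d}.
\]
Since $\ell(3)<9/4$, we have $w_{3d}\ge4w_d$. In the norm $\|\tau\|_w^2=\sum_dw_d\tau_d^2$ it follows that
\[
\|\tau\|_w\le\|\tau-\tau_{3\,\cdot}\|_w+\|\tau_{3\,\cdot}\|_w\le CQ_L^{1/2}+\tfrac12\|\tau\|_w .
\]
The left side is finite because $\tau_d=0$ for $d>\Lambda$. This completes \eqref{Q}.

By \eqref{Q}, the covariance of $\Pb_L$ is at most that of the family $\sqrt{Cg\ell(L)\ell(d)}\,X_{I,d}$, where the $X_{I,d}$ are independent with density proportional to $e^{-d\Tr X^2/2}$. Decreasing the covariance of a centred Gaussian increases the probability of every symmetric convex set \cite{Anderson}. Also, $\Pb(\|X_{I,d}\|\ge y)\le Ce^{-cdy^2}$ for $y\ge C$ \cite{Tao}. A union bound over $(I,d)$ gives \eqref{tail}. \qed
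\end{proof}

Let $R^{>L}$ be the part of $R$ with $|\bd|>L$. By \eqref{count}, \eqref{r} and \eqref{kappa},
\begin{equation}\label{R}
|R^{>L}|\lesssim g^{3/2}\,\ns^3\sum_{q>L/2}\frac{q^{9-3p}}{\ell(q)^{3/2}},\qquad |R|\lesssim\sqrt g\,\ns^3 .
\end{equation}
At $p=3$ the series converges because of the logarithm produced in Lemma~\ref{lem:run}. A cubic bound does not make $e^R$ integrable, so large fields need a separate estimate.

\begin{lemma}\label{lem:stab}
For every $m\ge0$, $\Ex\big[|e^R|(1+\ns)^m\big]\lesssim1$.
\end{lemma}

\begin{proof}
The region $\ns\le1$ is covered by \eqref{R}. Let $y\ge1$, and let $\Omega$ be the event $y\le\ns\le2y$. Choose $L$ by
\[
L^3=y^2/\ell(y).
\]
Then $y\le L^3\le y^2$, so $\ell(L)\asymp\ell(y)$.

In \eqref{r}, use the quadratic bound on $\operatorname{Re}r$ for $|\bd|\le L$ and the quartic bound for $|\bd|>L$. On $\Omega$ this gives
\[
\operatorname{Re}R-\tfrac12(Q_0-Q_L)\le Cg^2y^4\sum_{q>L/2}\frac{q^{9-4p}}{\ell(q)^2}\le\frac{Cg^2y^4}{L^3\ell(L)^2}\le\frac{Cg^2y^2}{\ell(y)} .
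\]
Therefore
\[
\Ex\big[|e^R|\,\mathbf 1_\Omega\big]\le\frac{\mathcal Z_L}{\mathcal Z_0}\,e^{Cg^2y^2/\ell(y)}\,\Pb_L(\ns\ge y).
\]
By \eqref{tail}, $\Ex_L\ns^2\lesssim\ell(L)$. Jensen's inequality then gives
\[
\log\frac{\mathcal Z_L}{\mathcal Z_0}\le\tfrac12\Ex_L(Q_0-Q_L)\lesssim g\ell(L)\sum_{q\le L}\frac{q^{9-2p}}{\ell(q)}\lesssim gL^3=\frac{gy^2}{\ell(y)} .
\]
Using \eqref{tail} once more, for small $g$,
\[
\Ex\big[|e^R|\,\mathbf 1_\Omega\big]\lesssim e^{-(c-Cg)y^2/\ell(y)}\le e^{-cy/2}.
\]
Summing over dyadic $y$ proves the lemma. \qed
\end{proof}

Since $\operatorname{Re}R\ge0$, we have $|e^R-1|\le|R|\,|e^R|$. Hence
\begin{equation}\label{small}
\Ex\big[|e^R-1|(1+\ns)^m\big]\lesssim\sqrt g .
\end{equation}
Furthermore $|\mathcal J|\le1$, and $1-\sin y/y\le y^2/6$ gives $|1-\mathcal J|\lesssim\eps^2\Lambda^3\ell(\Lambda)\ns^2$. So
\begin{equation}\label{J}
\Ex\big[|1-\mathcal J|\,|e^R|\big]\lesssim\sqrt\eps\,\ell(\Lambda)\longrightarrow0 .
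\end{equation}
The denominator in \eqref{gamma} is therefore at least $1/2$. That formula is an average against a complex measure of uniformly bounded total variation.

\subsection{The field theory limit}\label{sec:limit}

We now prove Theorem~\ref{main}.

\paragraph{Restoring the large spins.}
Let $\Pi$ project on the blocks with $|\bd|>\Lambda$, and let $\hat N_>=\dG(\Pi)$. On these blocks $\eps h\ge|\bd|/2$. So $\Tr b\Pi=O(\eps^\infty)$, meaning that it is smaller than every power of $\eps$, while $\Tr b$ is bounded by a power of $1/\eps$.

By \eqref{gamma} and $|G|\le b$, in the primed state every moment of $\hat N$ is bounded by a power of $1/\eps$, and every positive integer moment of $\hat N_>$ is $O(\eps^\infty)$. The Casimir $\sum\hat E^{I,d}_{aa'}\hat E^{I,d}_{a'a}$ is $d\hat N_{I,d}$ plus a sum of $\hat N_{I,d}(\hat N_{I,d}-1)$ transpositions, so it is at most $d\hat N_{I,d}^2$. Thus $\hat W_>=\hat W-\hat W'$ satisfies
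\[
0\le1-e^{-\hat W_>}\le\hat W_>\le2\lambda\big(\eps^2\hat N_>^2+(\Tr b\Pi)^2\big).
\]
All these operators commute with the primed state $\hat\rho'$. By Cauchy--Schwarz,
\[
\Tr\big[\hat\rho'(1+\hat N)^n(1-e^{-\hat W_>})\big]=O(\eps^\infty).
\]
Since $\hat\rho_\beta\propto\hat\rho'e^{-\hat W_>}$, we get $\gamma^{(n)}_\eps-\gamma_\eps'^{(n)}=O(\eps^\infty)$ in trace norm. The classical case is the same, with $\|\Pi\psi\|^2$ in place of $\eps\hat N_>$. It remains to take the limit in \eqref{gamma}.

\paragraph{The Gaussian part.}
Let $h_*=\lim h$, which exists on each block by Lemma~\ref{lem:run}. In both cases $\mathfrak m$ converges, with all its moments, to $e^{-\alpha h_*}\rd\alpha$. Define $Q_*$ and $R_*$ like $Q_0$ and $R$, using this measure and $\lim1/\lambda$.

Let $\mathcal X$ be the Hilbert space of all families $\sigma$ with squared norm $\sum_{I,d}d\Tr\sigma_{I,d}^2/(g\ell(d))$. Represent $Q_0$ by an operator $A_\eps$ on the subspace $d\le\Lambda$, and extend it by the identity. By \eqref{Q}, $c\le A_\eps\le C$. The form $Q_*$ obeys the same upper bound and defines an operator $A_*$.

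For finitely supported $\sigma$ and any $\tilde\sigma\in\mathcal X$, Cauchy--Schwarz gives
\[
\sum_\bd|\kappa_2-h_*^{-2}|\,|\Tr_\bd\Sigma\tilde\Sigma|\lesssim\Big(\sum_\bd|\kappa_2-h_*^{-2}|\Tr_\bd\Sigma^2\Big)^{1/2}\|\tilde\sigma\|_{\mathcal X}.
\]
The bracket tends to zero by dominated convergence, with majorant \eqref{kappa}. As $1/\lambda$ also converges, $A_\eps\to A_*$ strongly. The uniform lower bound then gives $A_\eps^{-1}\to A_*^{-1}$ strongly. So the finite-dimensional distributions of $\sigma$ converge to those of a centred Gaussian family, with expectation $\Ex_*$. This family is the same in the quantum and classical cases.

\paragraph{The correlation functions.}
Put $R^{\le L}=R-R^{>L}$. Every block contributes a nonnegative real part, so
\[
|e^{R^{\le L}}|\le|e^R|,\qquad |e^R-e^{R^{\le L}}|\le|R^{>L}|\,|e^R| .
\]
By Fatou's lemma on finitely many blocks, followed by monotone convergence, Lemma~\ref{lem:stab} also holds for $\Ex_*$ and $R_*$. So does \eqref{small}.

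By \eqref{R} and Lemma~\ref{lem:stab}, $\Ex|e^R-e^{R^{\le L}}|\to0$ as $L\to\infty$, uniformly in $\eps$, and likewise for $\Ex_*$. For fixed $L$, the function $e^{R^{\le L}}$ depends on finitely many matrices and converges locally uniformly. The same is true of $G(\Sigma)$ on each block. The functions $e^{R^{\le L}}$ are uniformly integrable: they are at most $e^{Cy^3}$ on $\ns\le y$, and the complement contributes $O(1/y)$.

Together with \eqref{J}, this shows that the matrix elements of \eqref{gamma} converge to those of
\begin{equation}\label{limit}
\gamma^{(n)}=n!\,P_{\rm sym}\big\langle\big((h_*-i\Sigma)^{-1}\big)^{\otimes n}\big\rangle_*,\qquad \langle X\rangle_*=\frac{\Ex_*[e^{R_*}X]}{\Ex_*[e^{R_*}]} .
\end{equation}
All the propagators are block diagonal and bounded by $C|\bd|^{-p}\ell(|\bd|)^{-1}$. This majorant is in the Schatten class of order $3$, because $\sum_qq^{9-3p}\ell(q)^{-3}<\infty$. So the convergence holds in that norm.

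The moments of $\mu_\eps$ with equal numbers of $\psi$ and $\bar\psi$ thus converge to \eqref{limit}. The others vanish by phase invariance. The second moment of the Sobolev norm $\|\psi\|_{H^{-4}}$ is bounded by $C\sum_qq^{9-8-p}$, so the $\mu_\eps$ are tight in $H^{-5}$. The limit moments obey
\[
|\langle v^{\otimes n},\gamma^{(n)}v^{\otimes n}\rangle|\le Cn!\,\langle v,h_*^{-1}v\rangle^n,
\]
with $C$ independent of $n$, and so they determine the finite-dimensional marginals. Hence $\mu_\eps$ converges weakly to a probability measure $\mu$ with moments \eqref{limit}. This proves (a) and (b).

\paragraph{The limit is interacting.}
On a block, the resolvent identity gives
\[
\|\gamma^{(1)}-h_*^{-1}\|\lesssim\sqrt{g\ell(|\bd|)}\,h_*^{-2}\lesssim\sqrt g\,h_*^{-1}.
\]
This is the covariance statement in (c).

Now take the one-dimensional block $(1,1,1,1)$, with field component $\psi_0$. There $\Sigma$ is a scalar and $h_*\in[2,8]$. The family $\sigma$ whose only nonzero entry is $\sigma_{1,1}=1$ has $\Sigma=1$, and it has $Q_0(\sigma)\le1/g$ by \eqref{rencond}. The variance of $\Sigma$ is $\sup_\sigma\Sigma^2/Q_0(\sigma)$, so $\Ex_*\Sigma^2\ge g$.

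Put $X=(h_*-i\Sigma)^{-1}-h_*^{-1}=i\Sigma/h_*^2+O(\Sigma^2)$. By \eqref{small},
\[
\langle X\rangle_*=O(g),\qquad \langle X^2\rangle_*=-h_*^{-4}\,\Ex_*\Sigma^2+O(g^{3/2}).
\]
For small $g$ we conclude that
\begin{align*}
\int|\psi_0|^4\rd\mu-2\Big(\int|\psi_0|^2\rd\mu\Big)^2&=2\big(\langle X^2\rangle_*-\langle X\rangle_*^2\big)\\
&\le-2g\,h_*^{-4}+Cg^{3/2}<0 .
\end{align*}
The left side vanishes for every phase-invariant Gaussian measure. This completes the proof of Theorem~\ref{main}. \qed

\medskip
The same steps evaluate the partition function. The proof of Lemma~\ref{lem:exact} gives $\Ex_{\rm b}\mathcal J=\exp\big(-\frac16\lambda\eps^2\sum_{d\le\Lambda}(d^2-1)\big)$, which tends to $1$. From \eqref{square} we then obtain
\begin{equation}
Z_{\beta(\eps)}=\frac{e^{2\lambda\sum_dd^2t_d^2}}{\det(1-e^{-\eps h})}\;\Ex_{\rm b}\big[e^{-\frac12\Tr b(b+\eps)\Sigma^2}\big]\,\big(\Ex_*e^{R_*}+o(1)\big).
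\end{equation}
All divergences lie in one explicit exponential and two Gaussian determinants. The last factor converges to a number of the form $1+O(\sqrt g)$.

\section{Conclusion}

For melonic gluing, we have replaced the formal relation of \cite{CK} between Gibbs states of tetrahedra and group field theory by a convergence theorem for all correlation functions. Renormalization appears as a trajectory of four generalized temperatures, and the Bose distribution supplies the ultraviolet regularization. At $p=3$ the limit is an interacting, just renormalizable and asymptotically free field theory.

The theorem requires a small renormalized coupling and gives no rate of convergence. It does not cover $p<3$, where this interaction is non-renormalizable by power counting. It also does not cover simplicial gluing, for which the Casimir structure used in Lemma~\ref{lem:exact} is absent.

\begin{thebibliography}{99}
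\bibitem{Jaynes} Jaynes, E.T.: Information theory and statistical mechanics II. Phys. Rev. 108, 171 (1957)
\bibitem{Oriti} Oriti, D.: Group field theory as the second quantization of loop quantum gravity. arXiv:1310.7786
\bibitem{CK} Chirco, G., Kotecha, I.: Generalized Gibbs ensembles in discrete quantum gravity. arXiv:1906.07113
\bibitem{CKO} Chirco, G., Kotecha, I., Oriti, D.: Statistical equilibrium of tetrahedra from maximum entropy principle. arXiv:1811.00532
\bibitem{LNR15} Lewin, M., Nam, P.T., Rougerie, N.: Derivation of nonlinear Gibbs measures from many-body quantum mechanics. arXiv:1410.0335
\bibitem{LNR21} Lewin, M., Nam, P.T., Rougerie, N.: Classical field theory limit of many-body quantum Gibbs states in 2D and 3D. arXiv:1810.08370
\bibitem{FKSS17} Fr\"ohlich, J., Knowles, A., Schlein, B., Sohinger, V.: Gibbs measures of nonlinear Schr\"odinger equations as limits of many-body quantum states in dimensions $d\le3$. Commun. Math. Phys. 356, 883 (2017)
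\bibitem{FKSS22} Fr\"ohlich, J., Knowles, A., Schlein, B., Sohinger, V.: The mean-field limit of quantum Bose gases at positive temperature. J. Amer. Math. Soc. 35, 955 (2022)
\bibitem{NZZ} Nam, P.T., Zhu, R., Zhu, X.: $\Phi^4_3$ theory from many-body quantum Gibbs states. arXiv:2502.04884
\bibitem{NYZ} Nam, P.T., Yang, Z., Zhu, X.: $\mathcal P(\Phi)_2$ theory from many-body quantum Gibbs states. arXiv:2607.23084
\bibitem{Liang} Liang, H.: An upper-symbol approach to $\Phi^4_d$ limits of Bose gases. arXiv:2609.26518
\bibitem{Lahoche} Lahoche, V.: Constructive tensorial group field theory II: the $U(1)$-$T^4_4$ model. arXiv:1510.05051
\bibitem{RVT4} Rivasseau, V., Vignes-Tourneret, F.: Constructive tensor field theory: the $T^4_4$ model. Commun. Math. Phys. 366, 567 (2019)
\bibitem{CF} Chandra, A., Ferdinand, L.: A stochastic analysis approach to tensor field theories. arXiv:2306.05305
\bibitem{Riv} Rivasseau, V.: Why are tensor field theories asymptotically free? EPL 111, 60011 (2015)
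\bibitem{RVT5} Rivasseau, V., Vignes-Tourneret, F.: Can we make sense out of ``Tensor Field Theory''? arXiv:2101.04970
\bibitem{KMPT} Klebanov, I.R., Milekhin, A., Popov, F., Tarnopolsky, G.: Spectra of eigenstates in fermionic tensor quantum mechanics. arXiv:1802.10263
\bibitem{LOR} Lahoche, V., Oriti, D., Rivasseau, V.: Renormalization of an Abelian tensor group field theory: solution at leading order. arXiv:1501.02086
\bibitem{Nelson} Nelson, E.: A quartic interaction in two dimensions. In: Mathematical Theory of Elementary Particles, pp. 69--73. MIT Press (1966)
\bibitem{COR} Carrozza, S., Oriti, D., Rivasseau, V.: Renormalization of an SU(2) tensorial group field theory in three dimensions. arXiv:1303.6772
\bibitem{Kirillov} Kirillov, A.A.: Lectures on the Orbit Method. American Mathematical Society (2004)
\bibitem{Anderson} Anderson, T.W.: The integral of a symmetric unimodal function over a symmetric convex set and some probability inequalities. Proc. Amer. Math. Soc. 6, 170 (1955)
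\bibitem{Tao} Tao, T.: Topics in Random Matrix Theory, Section 2.3. American Mathematical Society (2012)
\end{thebibliography}

\end{document}
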